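\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\begin{trivlist}\item[]{\bf #1.}}{\hfill$\square$\end{trivlist}}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{{\cal E}}
\newcommand{\Y}{{\cal Y}}
\newcommand{\D}{{\cal D}}
\newcommand{\J}{{\cal J}}
\renewcommand{\d}{{\rm d}}
\newcommand{\dc}{{\rm d}^{\rm c}}
\newcommand{\ddc}{{\rm dd}^{\rm c}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\eps}{\varepsilon}

\title{Speed of equidistribution for subvarieties\\ of any codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every endomorphism of $\P^k$ of degree $d\geq2$ and every $1<\lambda<d$, the preimages of a Zariski generic subvariety, of any codimension, converge to the Green current at the rate $(\lambda/d)^n$. This proves the speed conjecture of Dinh and Sibony, with the best exponent. The speed is still exponential if the subvariety is only assumed to meet the totally invariant sets properly.
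\end{abstract}

\section{Introduction}

Let $f$ be a holomorphic endomorphism of $\P^k$ of algebraic degree $d\geq 2$, and let $\omega$ be the Fubini-Study form of mass 1. The forms $d^{-n}f^{n*}\omega$ converge to the {\it Green current} $T$. It has continuous potentials, and its powers satisfy $f^*T^p=d^pT^p$ for $1\leq p\leq k$. The operator $f^*$ is defined and continuous on all positive closed currents \cite{DS07}.

An algebraic set $E$ is {\it totally invariant} if $f^{-1}(E)=E$. There are only finitely many such sets \cite{DS08}. Let $\Y$ be the family of their irreducible components, $\P^k$ included. It consists of the irreducible sets which are totally invariant under some iterate of $f$. The union $\E$ of its members other than $\P^k$ is the {\it exceptional set}. An algebraic set $H$ of pure codimension $p$ meets an irreducible set $Y$ {\it properly} if $\dim (H\cap Y)\leq\dim Y-p$; when $\dim Y<p$, this means that $H\cap Y=\emptyset$.

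Dinh and Sibony proposed proper intersection with the members of $\Y$ as a condition for $d^{-pn}f^{n*}[H]$ to converge to $\deg(H)T^p$ \cite[Conj.~1.4]{DS08}. They also conjectured that the convergence is {\it exponentially fast} for Zariski generic $H$, see \cite[Conj.~1.1]{Taflin}. The present paper is about this question of speed.

For points and hypersurfaces, convergence was obtained in \cite{FS, BD, DS03, FJ, DS08}. The speed conjecture was then proved by Dinh-Sibony for $p=k$ \cite{DS10} and by Taflin for $p=1$ \cite{Taflin}. For $1<p<k$, it is known when $f$ itself is generic \cite{DS09}. For arbitrary $f$, Ahn \cite{Ahn} obtained an exponential speed for currents which are smooth near a certain invariant algebraic set. This excludes all subvarieties of codimension $p$ once that set has dimension at least $p$. See also \cite{AV} for non-pluripolar currents. Our first theorem, with $X=\P^k$, proves the conjecture for all $f$ and $p$.

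\begin{theorem}\label{th1}
Let $X\subset\P^k$ be an irreducible algebraic set with $f(X)=X$. Let $1\leq p\leq\dim X$ and $1<\lambda<d$. There is a finite family ${\cal A}_\lambda\ni X$ of periodic irreducible subvarieties of $X$ with the following property. If $H\subset\P^k$ has pure codimension $p$ and meets each of them properly, then there is $C>0$ such that
$$\big|\big\langle d^{-pn}f^{n*}[H]\wedge[X]-\deg(H)\,T^p\wedge[X],\Phi\big\rangle\big|\leq C(\lambda/d)^n\|\Phi\|_{{\cal C}^2}$$
for all $n\geq0$ and all ${\cal C}^2$ test forms $\Phi$.
\end{theorem}

Every polarized endomorphism of a projective variety, singular or not, is of the form $f|_X$ \cite{Fakhruddin}. So the theorem applies to all such maps.

The rate $o(d^{-n})$ is impossible in general, whatever $p$ is. Take $f=[z_0^d:\cdots:z_k^d]$, $X=\P^k$ and $\gamma_t=[e^tz_0:z_1:\cdots:z_k]$. Since $\gamma_t\circ f^n=f^n\circ\gamma_{t/d^n}$, the currents $d^{n-pn}f^{n*}(\gamma_t^*[H]-[H])$ converge to $t\deg(H)$ times the Lie derivative of $T^p$ along this flow. The limit is not zero, because the flow moves $\supp(T^p)$.

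The family ${\cal A}_\lambda$ cannot be replaced by $\Y$: think of a fixed point of local degree $d-1$ in $\P^1$. With a smaller exponent, however, $\Y$ is enough.

\begin{theorem}\label{th2}
There is $c>0$, depending only on $f$, with the following property. Let $S$ be a strongly positive closed $(p,p)$-current of mass $1$. Assume that either
\begin{enumerate}
\item[\rm(i)] $S=[H]/\deg(H)$, where $H$ meets every member of $\Y$ properly, or
\item[\rm(ii)] $S$ is supported in a compact set $K$ disjoint from $\E$.
\end{enumerate}
Then, for all $n\geq0$ and all ${\cal C}^2$ test forms $\Phi$,
$$\big|\langle d^{-pn}f^{n*}S-T^p,\Phi\rangle\big|\leq C_Se^{-cn}\|\Phi\|_{{\cal C}^2},$$
where $C_S$ depends only on $f$ and on $H$ or $K$.
\end{theorem}

When $\E$ is empty, the convergence is therefore exponential and uniform over all currents. Luo-Meng \cite{LM} recently showed that the members of $\Y$ are linear. We do not use this fact.

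We start from the method used by Dinh for the decay of correlations of H\'enon maps \cite{Dinh}. One solves a $\ddc$-equation with a kernel of constant sign along the diagonal of a product space. The sign, together with integration by parts, turns estimates into cohomological computations. Currents can then be regularized at a scale depending on $n$. Section 2 gives a version of this resolution which is decomposed according to scales. It shows that a current regularized at scale $e^{-s}$ equidistributes with error $O(sd^{-n})$. As in \cite{DS09}, what remains is to control the finer scales.

For Theorem \ref{th1}, this is done by a \L ojasiewicz inequality along $H$ (Section 3). For Theorem \ref{th2}, we estimate the potential near the totally invariant sets, using a triple product (Section 4), and away from them, using Hardy inequalities (Section 5). Both theorems are proved in Section 6. The induction on invariant subvarieties follows the scheme of \cite{DS08, Taflin}.

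\section{Regularization and $\ddc$-resolution}

We refer to \cite{Demailly} for currents and Lelong numbers. Positive means strongly positive. We write $\Psi\preceq\Psi'$ when $\Psi'-\Psi$ is weakly positive; such an inequality can be multiplied by a positive current. The mass of $S$ is $\|S\|$, and $\|\Psi\|_Y$ is the mass of $\Psi\wedge[Y]$. The letters $C,c$ denote positive constants which may change from line to line. They depend only on $f$ and on the algebraic sets which have been fixed.

Put $L:=d^{-i}f^*$ in bidegree $(i,i)$, so that $L\,\ddc=d^{-1}\ddc L$. Write $\omega_n:=L^n\omega=\omega+\ddc g_n$, with $1\leq g_n\leq C$ and $|g_n-g_{n'}|\leq C(d^{-n}+d^{-n'})$.

Let $R$ be a positive closed current and $\Psi$ a smooth real form with $\ddc\Psi\preceq\Omega$, where $\Omega$ is smooth, positive and closed. If $\alpha,\alpha'$ are smooth positive closed $(1,1)$-forms of mass at most 2 and $\alpha-\alpha'=\ddc v$, then
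\begin{equation}\label{ipp}
\Big|\int R\wedge\Psi\wedge(\alpha^i-\alpha'^i)\Big|\leq C\|v\|_\infty\|\Omega\|\,\|R\|.
\end{equation}
To see this, integrate by parts once with $v-\min v$ and once with $v-\max v$.

We use the distance $\dist(x,z):=|x\wedge z|/(|x||z|)$, with $\dist(\cdot,\emptyset):=1$. By Lelong's volume bounds, the part of an algebraic set $Z$ of pure dimension $e$ in a ball of radius $r$ is covered by $C\deg(Z)(r/\delta)^{2e}$ balls of radius $\delta\leq r$. Hence, for the invariant probability measure $\d P$ on linear subspaces $P$ of codimension $e+1$,
\begin{equation}\label{crofton}
{\rm Prob}\{\dist(P,Z)\leq \delta\}\leq C\deg(Z)\delta^2.
\end{equation}

\L ojasiewicz's inequality will be used in two forms \cite[\S2.6]{BCR}. If $u,v$ are continuous semi-algebraic functions on a compact set and $\{u=0\}\subset\{v=0\}$, then $|v|^C\leq C|u|$. If $D\subset Y$ are algebraic sets, a semi-algebraic function on $Y\setminus D$ which is locally bounded below by positive constants is at least $c\,\dist(\cdot,D)^C$.

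For an algebraic set $Z\neq\P^k$ defined by a tuple $Q$ of polynomials of degree $e$, put $h_Z(x):=C-e^{-1}\log(|Q(x)|/|x|^e)\geq1$, and put $h_\emptyset:=1$. Then $\ddc h_Z\leq\omega$, and $h_Z$ is comparable to $1+|\log\dist(\cdot,Z)|$. Since $f$ is Lipschitz,
\begin{equation}\label{back}
h_Z\leq C(h_Z\circ f^i+i)\qquad\mbox{if } f(Z)\subset Z.
\end{equation}

Let $Y$ have pure dimension $m\geq1$, with $f(Y)=Y$. We fix a linear projection $\pi:Y\to\P^m$ whose center is disjoint from $Y$ (the identity if $Y=\P^k$). A nowhere dense algebraic set $D\subset Y$ is {\it admissible} if, for $x\in Y\setminus D$, the set $Y$ is smooth at $x$ and $f(x)$, and $\pi$ and $\pi\circ f$ are locally biholomorphic at $x$. The second form of \L ojasiewicz's inequality then gives:
\begin{itemize}
\item[(I)] For $x\in Y\setminus D$ and $\varrho:=e^{-Ch_D(x)}$, each of the maps $f:Y\to Y$, $\pi$ and $\pi\circ f$ is biholomorphic on $Y\cap B(x,\varrho)$. Its inverse is $\varrho^{-1}$-Lipschitz and is defined at least on the ball of radius $\varrho^3$ of the target around the image of $x$.
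\end{itemize}

We now define the kernels. On $\P^k\times\P^k$, for $0<t\leq1$, put
$$\varphi_t:=\tfrac12\log(\dist(x,z)^2+t^2),\qquad \Theta_t:=2\omega_x+2\omega_z+\ddc\varphi_t.$$
The form $\Theta_t-\omega_x-\omega_z$ is the pull-back of a Fubini-Study form by the map $[t^{-1}x\wedge z:x\otimes z]$. So $\omega_x+\omega_z\leq\Theta_t\leq Ct^{-2}(\omega_x+\omega_z)$. For small $t$, at a point where $\dist(x,z)\leq Ct$ and in unitary affine coordinates centered at $x$, it is comparable to $t^{-2}\ddc|z-x|^2+\ddc|x|^2$. At such points we get
\begin{equation}\label{theta}
\omega_x\leq C(\omega_z+t^2\Theta_t),\qquad \Theta_t^{k+i}\leq C\,\Theta_t^k\wedge\omega_x^i,
\end{equation}
and $u=\dist^2/t^2$ satisfies $\d u\wedge\dc u\pm\ddc u\leq C\Theta_t$. By Lelong's bound, if $Y$ has pure dimension $m$ and $\dist(y,Y)\leq t$, then
\begin{equation}\label{lelong}
\int_{Y\cap B(y,2t)}\Theta_t(\cdot,y)^m\geq c.
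\end{equation}

Fix a smooth non-increasing function $\chi$, equal to 1 on $[0,1]$ and to 0 on $[4,\infty)$, and put $\chi_t:=\chi(\dist^2/t^2)$. Let $S$ be a positive closed $(p,p)$-current of mass 1. For $e=0,1$, define smooth $(p-e,p-e)$-forms by
$$K^e_t(S)(x):=\int_z\chi_t\,\Theta_t^{k-e}\wedge S(z).$$
A small matrix $\xi\in\C^{k'}$, $k':=(k+1)^2$, gives the automorphism $\tau_\xi$ of $\P^k$ induced by ${\rm Id}+\xi$. Put $\tau(x,\xi):=\tau_\xi(x)$ and $\beta:=\ddc|\xi|^2$. For $t$ at most a small constant $t_0$, define
$$A^e_t(S):=\int_\xi\chi(|\xi|^2/t^2)\,(\beta/t^2)^{k'-e}\wedge\tau^*S.$$
Up to a constant factor, $A^0_t(S)$ is the {\it regularization} $S_{[t]}:=\int\tau_\xi^*S\,\d\rho_t(\xi)$, where $\rho_t$ is a smooth radial probability measure on $\{|\xi|\leq2t\}$. Unitary invariance gives $(\omega^p)_{[t]}=\omega^p$.

The next statement refines the resolution of \cite[Lemma 2.2]{Dinh}; see also \cite{BGS, DS09}.

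\begin{proposition}\label{resol}
For $0<\eps\leq t_0$ there is a smooth form $\Psi_\eps$ with
$$\ddc\Psi_\eps=\omega^p-S_{[\eps]},\qquad 0\preceq\Psi_\eps\preceq C\omega^{p-1}+C\int_\eps^1K^1_t(S)\frac{\d t}{t}.$$
We have $\|\Psi_\eps\|\leq C$, and $\Psi_\eps\preceq\Sigma$ for a smooth positive closed form $\Sigma$ of mass at most $C|\log\eps|$. For $\eps'<\eps$, the form $\Psi_{\eps'}-\Psi_\eps$ is positive and supported within distance $C\eps$ of $\supp(S)$. The constants depend only on $k$.
\end{proposition}

\begin{lemma}\label{compare}
There is $b\geq1$ such that $K^e_t(S)\preceq CA^e_{bt}(S)$ and $A^e_t(S)\preceq CK^e_{bt}(S)$ for small $t$.
\end{lemma}
\begin{proof}
By approximation we may take $S$ smooth, and by unitary invariance we may work at $x=0\in\C^k$. Put $z:=\tau_\xi(0)$ and ${\rm Id}+M:=D\tau_\xi(0)$. Together with the first row of $\xi$, these are holomorphic coordinates near $\xi=0$, in which $\beta$ is comparable to the Euclidean form. At $x=0$ we have $\d\tau=\d z+({\rm Id}+M)\d x$. We integrate out the first row, replace $M$ by $tM$, and substitute $\d z-({\rm Id}+tM)\d x$ for $\d z$. This substitution does not change an integral over $z$. So, up to constant factors and constant changes of the radii, $A^e_t(S)(0)$ is bounded above and below by
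$$\int_{|z|<t}S(z)\wedge\int_{|M|<1}\beta_M^{k-e}\,\d M,$$
where $\beta_M$ is the $(1,1)$-form of the Hermitian form $|t^{-1}(\d z-\d x)-M\d x|^2$.

On a given subspace of $\C^k\times\C^k$ of dimension $k-e$, the map $(\zeta,\zeta')\mapsto\zeta-M\zeta'$ is injective for generic $M$. By compactness of the Grassmannian, the inner integral is weakly comparable to $(t^{-2}\ddc|z-x|^2+\ddc|x|^2)^{k-e}$, hence to $\Theta_t^{k-e}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{resol}]
The forms $S_{[t_0]}$ are bounded in every ${\cal C}^l$ norm. Hodge theory gives a bounded solution of $\ddc\Psi_{t_0}=\omega^p-S_{[t_0]}$, which we make positive by adding $C\omega^{p-1}$.

Let $G_t\leq 0$ be the Newtonian potential with $\ddc G_t\wedge\beta^{k'-1}=\rho_t$. It increases with $t$, does not depend on $t$ where $|\xi|\geq2t$, and satisfies $|G_t|\leq C\max(|\xi|,t)^{2-2k'}$. Define
$$\Psi_\eps:=\Psi_{t_0}+\int_\xi(G_{t_0}-G_\eps)\,\beta^{k'-1}\wedge\tau^*S.$$
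This gives the equation and the assertion on $\Psi_{\eps'}-\Psi_\eps$. The integral is bounded by $C\int_\eps^{4t_0}A^1_t(S)\,\d t/t$, and Lemma \ref{compare} gives the upper bound.

The form $K^1_t(S)$ is bounded by the closed form $\int_z\Theta_t^{k-1}\wedge S(z)$, whose mass is a constant. This gives $\Sigma$. Finally, (\ref{theta}) and $S\wedge\omega^{k-p+1}=0$ yield $\|K^1_t(S)\|\leq Ct^2$, so $\|\Psi_\eps\|\leq C$.
\end{proof}

\section{A \L ojasiewicz inequality for generic subvarieties}

Let $X$ and $p$ be as in Theorem \ref{th1}. Near an invariant critical set, $f^n$ may contract very strongly. We show that this contraction is not seen in the directions transverse to a generic $H$. In this section constants may depend on $H$ and $\lambda$.

\begin{proposition}\label{loj}
For $\lambda>1$ there is a finite family ${\cal A}\ni X$ of periodic irreducible subvarieties of $X$ with the following property. If $H$ meets them properly, there are algebraic sets $Z_n\subset X$ of pure dimension $\dim X-p$ and degree at most $Ce^{Cn}$ such that, for $x\in X$ and $s\geq1$,
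$$\dist(f^n(x),H)\leq e^{-C\lambda^ns}\quad\Longrightarrow\quad\dist(x,Z_n)\leq e^{-s}.$$
\end{proposition}

The first lemma is an elementary case of the theory of analytic cocycles \cite{DinhCocycle}.

\begin{lemma}\label{visits}
Let $E$ be of pure dimension with $f(E)=E$, let $D\subset E$ be algebraic and nowhere dense, and let $0<\theta<1$. There are $N\geq1$ and a nowhere dense algebraic set $\partial E\subset E$ with $f(\partial E)=\partial E$ such that, for $x\in E$,
$$\#\{0\leq i<N:\ h_D(f^i(x))>Ch_{\partial E}(f^N(x))\}\leq\theta N.$$
\end{lemma}
\begin{proof}
We first find $\partial E$ such that, whenever $f^n(x)\notin\partial E$, at most $\theta n+C$ of the points $x,\ldots,f^{n-1}(x)$ are in $D$. We use induction on $\dim D$ and may assume $D$ irreducible. If $D$ is periodic, take its cycle. Otherwise $D':=D\cap\bigcup_{1\leq i\leq2/\theta}f^{-i}(D)$ has smaller dimension, and visits to $D\setminus D'$ are more than $2/\theta$ apart. Apply the induction hypothesis to $D'$ and $\theta/2$.

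Now use this with $\theta/2$ and take $N$ large. The $(\lfloor\theta N\rfloor+1)$-th smallest of the numbers $\dist(f^i(x),D)$, $0\leq i<N$, vanishes only if $f^N(x)\in\partial E$. We conclude by \L ojasiewicz's inequality.
\end{proof}

\begin{lemma}\label{zero}
Let $E$ be an algebraic set of pure dimension $m$. Take unitary affine coordinates centered at a point of $E$, and let $0<r\leq1$ and $\sigma\geq1$. Let $G:B(0,2r)\to\C^m$ be holomorphic with $|G|\leq C$. If $|G|\geq e^{-\sigma}$ on $E\cap\{|z|=r\}$ and $|G(0)|<e^{-\sigma}$, then $G$ has a zero $z\in E$ with
$$|z|\leq C\big(e^\sigma|G(0)|\big)^{1/(C\sigma^m)}.$$
\end{lemma}
\begin{proof}
The map $G$ is proper from $W:=E\cap B(0,r)\cap\{|G|<e^{-\sigma}\}$ to the ball of radius $e^{-\sigma}$. It is therefore a ramified covering. Its degree is
$$\delta=\int_W\big(\ddc\max(\log|G|,-\sigma-1)\big)^m\leq C\sigma^m,$$
by the Chern-Levine-Nirenberg inequality and the bound $Cr^{2m}$ for the volume of $E\cap B(0,2r)$. For a unit linear form $l$, the holomorphic function $\zeta\mapsto\prod_{z\in W,\,G(z)=\zeta}l(z)$ is bounded by 1 and vanishes at $G(0)$. By Schwarz's lemma its modulus at 0 is at most $2e^\sigma|G(0)|$. Averaging the logarithm over $l$ gives $\prod_{G(z)=0}|z|\leq C^\delta e^\sigma|G(0)|$.
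\end{proof}

\begin{proof}[Proof of Proposition \ref{loj}]
Fix a small $\eps>0$. We build a finite tree of pure-dimensional sets $E$ with $f(E)=E$, whose root is $X$. Nodes of dimension less than $p$ are leaves.

Let $E'$ be a node of dimension $m'\geq p$. For each ancestor $E$, choose successively $\dim E-m'$ homogeneous polynomials $Q=(Q_i)$ vanishing on $E'$, such that $E\cap\{Q=0\}$ has pure dimension $m'$. Write this set as $E'\cup E''$, where $E''$ has no component in common with $E'$. Choose an admissible set $D_{E'}\subset E'$ containing all the sets $E'\cap E''$.

The map $F:=\pi\circ f:E'\to\P^{m'}$ is finite and open. So there is $\ell=\ell_{E'}>1$ with $\dist(x,F^{-1}(\zeta))\leq C\dist(F(x),\zeta)^{1/\ell}$. Apply Lemma \ref{visits} to $D_{E'}$, with $\ell^\theta\leq e^\eps$. The children of $E'$ are the pure-dimensional parts of $\partial E'$. Let $\cal A$ be the family of the components of all nodes.

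Suppose that $H$ meets them properly. We can choose successively $p$ homogeneous polynomials $h=(h_1,\ldots,h_p)$ vanishing on $H$, such that $\{h=0\}$ still meets them properly. Indeed, before the last choice, the components to be avoided have too large a dimension to lie in $H$. So we may assume that $H=\{h=0\}$.

For a node $E$ of dimension $m\geq p$, put $Z^E_0:=E\cap H$ and $Z^E_{j+1}:=F^{-1}(\pi(Z_j^E))$. These sets have pure dimension $m-p$ and degree at most $Ce^{Cj}$, and $Z^E_j\supset E\cap f^{-j}(H)$. By the choice of $\ell$ and by (I), the functions $\Delta_j:=-\log\dist(\cdot,Z^E_j)$ satisfy on $E$
\begin{equation}\label{step}
\Delta_{j+1}\geq\ell^{-1}\Delta_j\circ f-C\qquad\mbox{and}\qquad\Delta_{j+1}\geq\Delta_j\circ f-Ch_{D_E}.
\end{equation}
Let $P_E(x,j,\sigma)$ be the statement that, for all $s\geq1$, the inequality $\dist(f^j(x),H)\leq e^{-\sigma s}$ implies $\Delta_j(x)\geq s$. \L ojasiewicz's inequality gives $P_E(x,0,C)$.

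Fix $n$ and consider only $j\leq n$. Call $\sigma$ {\it moderate} if it has the form $Ce^{\kappa\eps n}$, where $\kappa$ depends only on $k$. We prove by induction on $m$ that $P_E(x,j,\sigma)$ holds for all $x\in E$ with a moderate $\sigma$. The inductions below have length at most $k$, and each stage raises $\sigma$ to a power bounded in terms of $k$. For $E=X$ and $e^{\kappa\eps}\leq\lambda$, this gives the proposition.

\medskip\noindent
{\it Step 1. For each descendant $E'$ of $E$, there is a moderate $\sigma$ such that $P_E(x,j,\sigma)$ holds if $x\in E$ and $\dist(x,E')\leq e^{-\sigma}$.}

We use induction on $m':=\dim E'$. If $m'<p$, then $E'\cap H=\emptyset$ and $\dist(f^j(x),E')\leq e^{Cn-\sigma}$. So the statement is empty for $\sigma$ a large multiple of $n+1$.

Let $m'\geq p$. Take a moderate $\sigma_1\geq n+1$ for which $P_{E'}$ holds on $E'$ and Step 1 holds for the children of $E'$. Let $N$ be the integer attached to $E'$ by Lemma \ref{visits}. For $i\leq N$, (\ref{step}) shows that $P_E(f^i(x),j-i,\sigma)$ implies $P_E(x,j,C\sigma)$. So we may assume $j>N$.

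Let $x'\in E'$ be closest to $x$. If $\dist(f^N(x'),\partial E')\leq e^{-2\sigma_1}$, we conclude by Step 1 for a child of $E'$, applied to $f^N(x)$. Otherwise, Lemma \ref{visits} gives $i<N$ with $h_{D_{E'}}(f^i(x'))\leq C\sigma_1$. We replace $x,x',j$ by $f^i(x),f^i(x'),j-i$. Then $\dist(x',E'')\geq e^{-C\sigma_1}$.

Take unitary affine coordinates centered at $x$ and at $f^j(x)$, and dehomogenize $Q$ and $h$ in them. Let $r_0:=e^{-C'\sigma_1}$ with $C'$ large. Then $B(0,4r_0)$ is disjoint from $E''$, and $f^j$ maps it into the unit ball.

We claim that there are a linear map $l:\C^k\to\C^{m'-p}$ of norm at most 1, a radius $r\in[r_0/2,r_0]$ and $\delta=e^{-C\sigma_1}$ such that
\begin{equation}\label{sphere}
|l(z)|+\dist(z,Z_j^{E'})\geq\delta\qquad\mbox{for }|z|=r.
\end{equation}
Cover $Z^{E'}_j\cap B(0,2r_0)$ by $Ce^{Cn}(r_0/\delta)^{2(m'-p)}$ balls of radius $\delta$. For random $l$ and $r$, the set $\{|z|=r,\ |l(z)|\leq\delta\}$ passes within $C\delta$ of a given ball with probability at most $C(\delta/r_0)^{2(m'-p)+1}$. The claim follows.

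Put $G:=(l,\ Q-Q(x),\ h\circ f^j)$, with values in $\C^m$. Put $\sigma_2:=C''\sigma_1^2$ with $C''$ large. We may assume $\dist(x,E')\leq e^{-\sigma_2}$. Suppose that $z\in E$, $|z|=r$ and $|G(z)|<e^{-\sigma_2}$. Then $|Q(z)|\leq Ce^{-\sigma_2}$, so $z$ is within $e^{-c\sigma_2}$ of a point $z'\in E'\cup E''$. By the choice of $r_0$, we have $z'\in E'$. Moreover $\dist(f^j(z'),H)\leq e^{-c\sigma_2}$, so $P_{E'}$ gives $\dist(z',Z^{E'}_j)\leq e^{-c\sigma_2/\sigma_1}$. For large $C''$ this contradicts (\ref{sphere}).

So $|G|\geq e^{-\sigma_2}$ on $E\cap\{|z|=r\}$. We have $|G(x)|\leq C\dist(f^j(x),H)$, and the zeros of $G$ on $E$ lie in $Z_j^E$. Lemma \ref{zero} gives $P_E(x,j,C\sigma_2^m)$.

\medskip\noindent
{\it Step 2. General points of $E$.}

Let $\sigma$ be given by Step 1 for the children of $E$. Let $t\leq j$ be the first time at which $\dist(f^t(x),\partial E)\leq e^{-\sigma}$, with $t:=j$ if there is none. Then $P_E(f^t(x),j-t,C\sigma)$ holds. By Lemma \ref{visits}, we have $h_{D_E}(f^i(x))\leq C\sigma$ for all $i<t$, with at most $\theta n+C$ exceptions. Use the first inequality of (\ref{step}) at the exceptional times and the second at the others. We get
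$$\Delta_j(x)\geq ce^{-\eps n}\Delta_{j-t}(f^t(x))-Cn\sigma.$$
Hence $P_E(x,j,C(n+1)e^{\eps n}\sigma^2)$ holds.
\end{proof}

\section{Estimates near a subvariety}

Let $Y$ be an irreducible algebraic set of dimension $m\geq p$, and put $a:=m-p+1$. A positive closed $(p,p)$-current $S$ of mass 1 is {\it $\eta$-balanced along $Y$} if there are an integer $n$ and a smooth form $\Psi\succeq0$ such that $S':=\omega_n^p-\ddc\Psi$ is positive and
$$d^{-n}\leq\eta,\qquad\|\Psi\|_Y\leq\eta,\qquad|\langle S-S',\Phi\rangle|\leq\eta\|\Phi\|_{{\cal C}^1}\ \mbox{ for all }\Phi.$$
Although this is a weak condition, it controls $S$ near $Y$ at all small scales. Throughout the section, $R$ is a positive closed current of bidimension $(p-1,p-1)$ and mass 1. The constants do not depend on $R$ or $S$.

\begin{proposition}\label{near}
Let $S$ be $\eta$-balanced along $Y$, with $\eta$ small. If $C|\log\eta|\leq s'\leq s$ and $e^{-s}\leq t\leq e^{-s'}$, then
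$$\int_{\{\dist(\cdot,Y)\leq e^{-s'}\}}K^1_t(S)\wedge R\leq C(s/s')^{2k}\eta^c.$$
\end{proposition}

We first treat scales which are powers of $\eta$. Since $\omega_n\leq e^{Cn}\omega$, there are $0<\gamma\leq1$ and integers $n(t)$ such that $d^{-n(t)}\leq Ct^\gamma$ and $\omega_{n(t)}^p\leq t^{-1}\omega^p$. Put
$$\Phi_r(x):=\int_y\chi_r\,\Theta_r^{m-1}\wedge R(y).$$

\begin{lemma}\label{coarse}
If $S$ is $\eta$-balanced along $Y$ and $0<t\leq r$ are small, then
$$\|K^1_t(S)\|_Y\leq C(t^\gamma+\eta t^{-C}),\qquad
\int_YK^0_t(S)\wedge\Phi_r\leq C(r^\gamma+r^{-2m}t^\gamma+\eta t^{-C}).$$
\end{lemma}
\begin{proof}
Both left sides are values of $S$ on forms of ${\cal C}^1$ norm at most $t^{-C}$. So we may replace $S$ by $S'$, and then $K^e_t$ by $A^e_{bt}$ (Lemma \ref{compare}). Add to $\Psi$ the form
$$\big(g_{n(t)}-g_n+\|g_{n(t)}-g_n\|_\infty\big)\sum_i\omega_n^i\wedge\omega_{n(t)}^{p-1-i}.$$
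We then have $S'=\omega_{n(t)}^p-\ddc\Psi$ with $\Psi\succeq0$ and $\|\Psi\|_Y\leq C(\eta+t^\gamma)$.

For $C$ large, the function $u(\xi):=Ct^{-1}|\xi|^2-\|\tau_\xi^*\Psi\|_Y$ satisfies
$$\ddc u\geq\int_{x\in Y}\omega_x^a\wedge\tau^*S'\geq0.$$
On the ball $|\xi|\leq2bt$ we have $u\leq Ct$, and $u(0)\geq-C(\eta+t^\gamma)$. By the submean inequality, the means of $|u|$ and of $\|\tau_\xi^*\Psi\|_Y$ on this ball are at most $C(\eta+t^\gamma)$. By Stokes' formula, $\|A^1_{bt}(S')\|_Y$ is at most $C$ times the mean of $|u|$. This gives the first estimate.

For the second, we must bound the mean of $\int_Y\tau_\xi^*S'\wedge\Phi_r$. We have $\pm\ddc\Phi_r\leq C\int_y\Theta_r^m\wedge R(y)$. The last form is closed, has bounded mass, and is at most $Cr^{-2m}\omega^a$. So the term $\ddc\Psi$ contributes at most $Cr^{-2m}(\eta+t^\gamma)$. In the other term, (\ref{ipp}) allows us to replace $\omega_{n(t)}$ by $\omega_{n(r)}$, at the cost of $Cr^\gamma$. What remains is at most
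$$Cr^{-1}\int\chi_r\,([Y]\otimes R)\wedge\omega_x^p\wedge\Theta_r^{m-1}.$$
By (\ref{theta}) and $R\wedge\omega^p=0$, this is at most $Cr\int([Y]\otimes R)\wedge\Theta_r^{m+p-1}\leq Cr$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{near}]
The argument is modeled on Demailly's comparison theorem for Lelong numbers \cite[Ch.~III]{Demailly}. On $(\P^k)^3$, with coordinates $(x,y,z)$, consider the current $Q:=[Y]\otimes R\otimes S$. Its dimension is $q:=m+k-1<2k$. Put $\tilde\omega:=\omega_x+\omega_y+\omega_z$ and $t':=e^{-s'}$. Fix an integer $A$ with $A\gamma\geq4k+1$, and define
$$\phi:=\tfrac12\log\big(\dist(x,z)^2+\dist(x,y)^{2A}\big),\qquad v:=\varphi_t(y,z)+\varphi_{t'}(x,y)-1.$$
Then $\ddc\phi\geq-A\tilde\omega$ and $-3s\leq v\leq0$. Also $4\tilde\omega+\ddc v\geq\Theta_t(y,z)+\Theta_{t'}(x,y)$. If $\dist(y,z)\leq2t$ and $\dist(x,y)\leq2t'$, then $\phi<-s'/2$. By (\ref{lelong}) and Fubini's theorem, the integral in the proposition is at most
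\begin{equation}\label{triple}
C\int_{\{\phi<-s'/2\}}Q\wedge(4\tilde\omega+\ddc v)^q.
\end{equation}

The continuous function $w:=\max\big(\phi,\ \frac{s'}{12s}v-\frac{s'}4\big)$ is $A\tilde\omega$-p.s.h. It equals the second entry on $\{\phi<-s'/2\}$, and equals $\phi$ on $\{\phi>-s'/4\}$. Let $r:=\eta^{c_0}$, with $c_0$ small, and $r_1:=r^A$. We have $\log r_1\geq-s'/4$. So (\ref{triple}) is at most
$$C(s/s')^q\int_{\{\phi\leq\log r_1\}}Q\wedge(A\tilde\omega+\ddc w)^q.$$

Fix a smooth function $\vartheta$ on $[0,\infty)$ equal to $\frac12\log$ on $[1,\infty)$, and put $w':=\log r_1+\vartheta(e^{2\phi}/r_1^2)$. We have $w'=w$ on $\{\phi>\log r_1\}$, and total masses are cohomological. So the last integral does not change if $w$ is replaced by $w'$. On its domain, $\pm\ddc w'\leq C(\Theta_{r_1}(x,z)+\Theta_r(x,y))$. It is therefore at most $C\sum_iJ_i$, where
$$J_i:=\int\chi_{r_1}(x,z)\chi_r(x,y)\,Q\wedge\Theta_{r_1}(x,z)^i\wedge\Theta_r(x,y)^{q-i}.$$

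For $i<k$, bound $\Theta_r$ by $Cr^{-2}(\omega_x+\omega_y)$. Only the term $\omega_y^{p-1}\wedge\omega_x^{a+k-1-i}$ contributes. Since $\omega_x\leq\Theta_{r_1}$, we get $J_i\leq Cr^{-4k}\|K^1_{r_1}(S)\|_Y$. For $i\geq k$, (\ref{theta}) and $\omega_x\leq\Theta_r$ give $J_i\leq CJ_k=C\int_YK^0_{r_1}(S)\wedge\Phi_r$. By Lemma \ref{coarse} and the choice of $A$, we have $\sum J_i\leq C(r^\gamma+\eta r^{-C})$. This is at most $C\eta^c$ when $c_0$ is small.
\end{proof}

\section{Estimates away from the exceptional set}

Now let $Y$ be irreducible of dimension $m\geq p$ with $f^{-1}(Y)=Y$, and put $a:=m-p+1$. Let $E$ be the union of the members of $\Y$ strictly contained in $Y$. It is totally invariant. In the following estimate, $S$ is arbitrary.

\begin{proposition}\label{away}
There are $c>0$ and $C_1\geq1$ such that the following holds for $n$ large and all integers $\sqrt n\leq I\leq n/C_1$. Let $S,\Sigma$ be smooth positive closed forms, and let $\Psi$ be smooth with $\ddc\Psi=\omega^p-S$ and $0\preceq\Psi\preceq\Sigma$. Then
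$$\int_{Y\cap\{h_E\circ f^n\leq d^{n-C_1I}\}}L^n\Psi\wedge\omega^a\leq C\|\Psi\|_Y+e^{-cI}(d^n+\|\Sigma\|).$$
\end{proposition}

Fix an admissible set $D\subset Y$. As in the volume estimates of \cite{FS, FJ}, the distortion of $f^l$ is governed by a Jacobian cocycle. We use
$$\J_l:=\sum_{t=0}^lh_D\circ f^t.$$
Composing the inverses given by (I) and using Cauchy's estimates, we obtain:
\begin{itemize}
\item[(II)] If $x\in Y$ and $\J_l(x)\leq s$, then $\pi\circ f^l:Y\to\P^m$ has an inverse branch through $x$ on the ball of radius $e^{-Cs}$ around the image of $x$. Its derivatives of order at most 2 are bounded by $e^{C's}$.
\end{itemize}
We will show that, outside a set of small mass, $\J_l$ is much smaller than $d^l$ at some time $l$ close to $n$.

Put $\mu_y^t:=d^{-kt}f^{t*}\delta_y$. These are the laws of a Markov chain $y=y_0,y_1,\ldots$ of successive preimages. The multiplicity of $f$ is generically constant on $Y$. Hence, for a smooth $(m,m)$-form $\Omega$,
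\begin{equation}\label{fibre}
[Y]\wedge L^t\Omega=\int_{y\in Y}\mu^t_y\ \Omega(y).
\end{equation}

\begin{lemma}\label{markov}
For $I$ large and all $y\in Y\setminus E$, we have $\mu^I_y\{h_D>d^Ih_E(y)\}\leq e^{-cI}$.
\end{lemma}
\begin{proof}
The unordered $d^k$-tuple $f^{-1}(y)$ depends continuously and semi-algebraically on $y$. So it is H\"older continuous, with some exponent $1/\ell<1$. Fix $\theta>0$ with $\ell^{2\theta}\leq\sqrt d$.

We claim that there is $N$ such that $\sum_{i=1}^N\mu_y^i(D)\leq\theta N$ for all $y\in Y\setminus E$; compare \cite{DS03, Gignac}. Otherwise, choose a counterexample for each $N$, and let $\nu$ be the setwise limit of the corresponding averages $N^{-1}\sum\mu^i_y$ along a free ultrafilter. It is finitely additive, with $\nu(D)>0$ and $\nu(E)=0$. For every set $Z\subset Y$, it satisfies $\nu(f^{-1}(Z))=\nu(Z)$ and $\nu(Z)\geq d^{-k}\nu(f(Z))$.

Consider the irreducible algebraic sets of positive measure and of least dimension. They meet pairwise in null sets. So their measures have a maximum, attained by finitely many of them. Let $Z$ be one of these. Every component of $f^{-1}(f(Z))$ maps onto $f(Z)$, so has positive measure, and these measures add up to $\nu(f(Z))$. Maximality forces $f^{-1}(f(Z))=Z$ and $\nu(f(Z))=\nu(Z)$. The union of these sets $Z$ is thus totally invariant, of dimension less than $m$. It lies in $E$, a contradiction.

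By the claim and the second form of \L ojasiewicz's inequality,
$$\sum_{i=1}^N\mu^i_y\{h_D>Ch_E(y)\}\leq\theta N.$$
Put $s:=C'Ih_E(y)$, with $C'$ so large that (\ref{back}) gives $Ch_E(y_i)\leq s$ for $i\leq I$. Call $i$ {\it critical} if $h_D(y_i)>s$. Apply Azuma's inequality to blocks of length $N$. Outside an event of probability $e^{-cI}$, at most $2\theta I$ indices $1\leq i\leq I$ are critical.

Put $t:=\frac12\exp(-d^Is)$ and $\alpha:=L^I\Theta_t(\cdot,y)$. Then $\alpha-2\omega$ has a potential bounded by $Cs$. Applying (\ref{ipp}) to smooth concave truncations of $h_D$, we get $\int_Yh_D\,\alpha^m\leq Cs$. By (\ref{fibre}) and (\ref{lelong}), there is $y'\in Y\cap B(y,2t)$ with $\int h_D\,\d\mu^I_{y'}\leq Cs$.

Couple the chains starting at $y$ and $y'$ by H\"older matchings of the fibers. The numbers $\Delta_i:=-\log\dist(y_i,y_i')$ satisfy $\Delta_0\geq d^Is$ and $\Delta_i\geq\Delta_{i-1}/\ell-C$. If $i$ is not critical and $\Delta_i\geq Cs$, then (I) improves this to $\Delta_i\geq\Delta_{i-1}-Cs$. When there are at most $2\theta I$ critical indices, induction on $i$ gives
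$$\Delta_I\geq\ell^{-2\theta I}d^Is-CIs\geq\tfrac12d^{I/2}s.$$
If moreover $h_D(y_I)>d^Ih_E(y)$, it follows that $h_D(y'_I)\geq cd^{I/2}s$. By the choice of $y'$, this has probability at most $Cd^{-I/2}$.
\end{proof}

We have to pass from this estimate on fibers to an estimate in positive dimension. For a positive closed current $R$ of bidimension $(1,1)$ and a smooth function $\psi$, put $\D(\psi):=\int\d\psi\wedge\dc\psi\wedge R$. Let $v>0$ be smooth with $\ddc v\leq\alpha-\alpha'$, where $\alpha,\alpha'\geq0$, and put $\gamma_v:=\d\log v\wedge\dc\log v$. Then $\gamma_v+\alpha'/v\leq\alpha/v-\ddc\log v$. Stokes' formula and the Cauchy-Schwarz inequality give the Hardy inequality
\begin{equation}\label{hardy}
\int\psi^2\Big(\frac{\gamma_v}2+\frac{\alpha'}v\Big)\wedge R\leq2\D(\psi)+\int\psi^2\,\frac\alpha v\wedge R.
\end{equation}
For $v=g_n$, it implies
\begin{equation}\label{poincare}
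\int\psi^2\omega\wedge R\leq C\D(\psi)+C\int\psi^2\omega_n\wedge R.
\end{equation}

Fix $n$ and $I$, and put $\Lambda:=d^I$. For $0\leq t\leq n-I$, $\kappa>0$ and $b\geq0$, define
$$u_t:=d^{-t}(h_D+g_{n-t})\circ f^t,\qquad w_t:=d^{-t}\Lambda^2(h_E+g_{n-t-I})\circ f^{t+I},$$
$$B_t(\kappa,b):=\{u_t>\kappa\Lambda^b,\ w_t<\kappa\Lambda^{-b}\}.$$
We have $\ddc u_t\leq\omega_n$ and $\ddc w_t\leq\Lambda^3\omega_n$. For large $I$, we have $h_D\circ f^t>d^Ih_E\circ f^{t+I}$ on $B_t(\kappa,0)$. So Lemma \ref{markov} gives:
\begin{itemize}
\item[(III)] For $x$ with law $\mu_y^{t'}$, where $y\in Y$ and $t'\geq t+I$, the event $B_t(\kappa,0)$ depends only on $f^t(x)$. Its conditional probability given $f^{t+I}(x)$ is at most $e^{-cI}$.
\end{itemize}
We say that a form {\it comes from time $t$} if it is the pull-back by $f^t$ of a smooth positive closed form.

\begin{lemma}\label{cutoff}
Let $b\geq1$. There is a smooth function $0\leq\rho\leq\log\Lambda$, equal to $\log\Lambda$ on $B_t(\kappa,b)$ and to $0$ outside $B_t(\kappa,b-1)$, with the following properties. We have $\d\rho\wedge\dc\rho\leq\Omega$, where $\Omega$ comes from time $t$ and $\|\Omega\|\leq C_0\Lambda^{b+3}/\kappa$. For all $R$ and $\psi$,
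$$\int\psi^2\,\d\rho\wedge\dc\rho\wedge R\leq C_0\D(\psi)+C_0\frac{\Lambda^{b+3}}\kappa\int\psi^2\omega_n\wedge R.$$
Here $C_0$ is an absolute constant.
\end{lemma}
\begin{proof}
Let $\chi_0$ be smooth and non-decreasing, equal to 0 on $(-\infty,0]$ and to 1 on $[1,\infty)$. Put
$$\rho:=(\log\Lambda)\,\chi_0\big(\log_\Lambda(u_t/\kappa)-b+1\big)\,\chi_0\big(\log_\Lambda(\kappa/w_t)-b+1\big).$$
Put $\kappa':=\kappa\Lambda^{-b}$. Let $\vartheta$ be smooth, concave, non-decreasing and eventually constant, with $\vartheta(u)=u+\kappa'$ for $u\leq\kappa\Lambda^b$. The functions $v_1:=\vartheta(u_t)$ and $v_2:=\vartheta(w_t)$ are smooth, with $v_i\geq\kappa'$ and $\ddc v_i\leq\Lambda^3\omega_n$.

Each factor of $\rho$ varies only where the corresponding function $u_t$ or $w_t$ lies in $[\kappa',\kappa\Lambda^b]$. Hence $\d\rho\wedge\dc\rho\leq C(\gamma_{v_1}+\gamma_{v_2})$ with $C$ absolute. Take $\Omega:=C\sum_i(\Lambda^3\omega_n/\kappa'-\ddc\log v_i)$ and apply (\ref{hardy}).
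\end{proof}

The next lemma is the main point. Its proof uses an exponential weight, as in Agmon's estimates. Put $\kappa_0:=\Lambda^{-k-2}$.

\begin{lemma}\label{many}
For $0\leq b\leq m$ and $A>0$, there is an integer $N=N(b,A)$ such that the following holds for $I$ large, uniformly in $n$. Let $0\leq t_1<\cdots<t_N\leq n-I$ have gaps at least $I$. Let $\Sigma$ be an $(m-b,m-b)$-form of mass $1$ which comes from time $t_N+I$. Then
$$\int_{Y\cap\bigcap_iB_{t_i}(\kappa_0,b)}\Sigma\wedge\omega^b\leq\Lambda^{-A}.$$
\end{lemma}
\begin{proof}
For $b=0$, (\ref{fibre}) and (III) give the bound $\deg(Y)e^{-cNI}$, which suffices.

Let $b\geq1$ and assume the lemma for $b-1$. Put $e:=2k+5$, $A':=A+e$ and $N':=N(b-1,2A')$. Choose $N$ so large that $\delta:=(8C_0NN')^{-1/2}$ satisfies $\delta(N-N')\geq2A'$. In this proof $C$ may depend on $N$. Put $R:=[Y]\wedge\Sigma\wedge\omega^{b-1}$. Let $\rho_i,\Omega_i$ be given by Lemma \ref{cutoff} for $B_{t_i}(\kappa_0,b)$. Note that $\Lambda^{b+3}/\kappa_0\leq\Lambda^e$.

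For $1\leq i\leq N+1$, let $W_i$ be the set of points lying in at least $N'$ of the sets $B_{t_{i'}}(\kappa_0,b-1)$ with $i'<i$. The form $\Omega_i\wedge\Sigma$ comes from time $t_i$, and $\omega_n\wedge\Sigma$ comes from time $t_N+I$. So the induction hypothesis gives
\begin{equation}\label{induct}
\int_{W_i}\Omega_i\wedge R\leq C\Lambda^{e-2A'},\qquad\int_{W_{N+1}}\omega_n\wedge R\leq C\Lambda^{-2A'}.
\end{equation}
Put $\rho:=\sum\rho_i$. At each point $x$, there are at most $N'$ indices with $\d\rho_i(x)\neq0$ and $x\notin W_i$. Therefore
\begin{equation}\label{rank}
\d\rho\wedge\dc\rho\leq2N'\sum_i\d\rho_i\wedge\dc\rho_i+2N\sum_i{\bf 1}_{W_i}\Omega_i.
\end{equation}

By the choice of $N$, there is a smooth function $\zeta$ with $0\leq\zeta'\leq\delta(1+\zeta)$, equal to 0 up to $N'\log\Lambda$ and to $\Lambda^{A'}$ from $N\log\Lambda$ on. The function $\psi:=\zeta(\rho)$ vanishes outside $W_{N+1}$. By (\ref{rank}), Lemma \ref{cutoff} and (\ref{induct}),
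$$\D(\psi)\leq2\delta^2\int(1+\psi^2)\,\d\rho\wedge\dc\rho\wedge R\leq4\delta^2NN'C_0\D(\psi)+C\Lambda^e.$$
The coefficient of $\D(\psi)$ on the right is $1/2$, so $\D(\psi)\leq C\Lambda^e$. Then (\ref{poincare}) and (\ref{induct}) give $\int\psi^2\omega\wedge R\leq C\Lambda^e$. We have $\psi=\Lambda^{A'}$ on $\bigcap B_{t_i}(\kappa_0,b)$. So the integral in the lemma is at most $C\Lambda^{e-2A'}\leq\Lambda^{-A}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{away}]
Put $N:=N(a,1)$, $b_0:=k+8$ and $C_1:=(N+1)b_0+2k+7$. Consider the $N$ times $l=n-ib_0I$, $1\leq i\leq N$, and the sets $G_l:=Y\cap\{\J_l\leq d^l/\Lambda\}$. For large $n$ we have $n+1\leq\Lambda$.

\medskip\noindent
{\it Outside the sets $G_l$.} Let $x\notin G_l$ be in the domain of integration. There is $t\leq l$ with $h_D(f^t(x))>d^l\Lambda^{-2}$. Using (\ref{back}) and the choice of $C_1$, we get
$$u_t(x)>d^{l-t}\kappa_0\Lambda^k,\qquad w_t(x)\leq d^{n-t}\Lambda^{4-C_1}<d^{l-t}\kappa_0\Lambda^{-k-b_0}.$$
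If $l-t\leq(b_0-1)I$, then $x\in B_t(\kappa_0,a)$. Otherwise $x\in B_t(\kappa,1)$ with $\kappa:=d^{l-t}\kappa_0\geq\Lambda^5$.

We measure these sets with $[Y]\wedge L^n\Sigma\wedge\omega^a$. For a set of the second kind, take $\psi:=\rho/\log\Lambda$ from Lemma \ref{cutoff}, and apply (\ref{poincare}) $a$ times. By (\ref{fibre}) and (III), its measure is at most
$$C\Lambda^{-1}\|\Sigma\|+C\int_Y\psi^2L^n(\Sigma\wedge\omega^a)\leq Ce^{-cI}\|\Sigma\|.$$
There are at most $N(n+1)$ such sets. If $x$ is in none of them and in no $G_l$, it belongs to $N$ sets $B_t(\kappa_0,a)$ whose times have gaps at least $I$. By Lemma \ref{many}, these points have measure at most $(n+1)^N\Lambda^{-1}\|\Sigma\|$. Since $I\geq\sqrt n$ and $\Psi\preceq\Sigma$, the complement of $\bigcup G_l$ contributes at most $e^{-cI}\|\Sigma\|$.

\medskip\noindent
{\it On a set $G_l$.} Put $F:=\pi\circ f^l$ and $s:=d^l/\Lambda$. We may assume $G_l\neq\emptyset$, so $s\geq l+1$. Consider on $\P^m$ the positive closed current $R:=d^{-(p-1)l}F_*([Y]\wedge\omega^a)$, of mass $\deg Y$.

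Let $\sigma$ be the inverse branch (II) through $x\in G_l$. Since $F$ is $e^{C(l+1)}$-Lipschitz, we have $\sigma^*\omega\geq e^{-Cs}\omega$. So, if $\eps:=e^{-C''s}$ with $C''$ large, then $\sigma^*\omega\leq2\tau_\xi^*\sigma^*\omega$ at $F(x)$ for all $|\xi|\leq2\eps$. Here $\tau_\xi$ acts on $\P^m$. Different points of a fiber give branches with disjoint images. Summing over the branches and averaging over $\xi$, we get $d^{-(p-1)l}F_*({\bf 1}_{G_l}\omega^a)\leq2^aR_{[\eps]}$. With $\Psi':=L^{n-l}\Psi$, it follows that
$$\int_{G_l}L^n\Psi\wedge\omega^a\leq2^a\int_Y\Psi'\wedge\pi^*R_{[\eps]}.$$

Apply Proposition \ref{resol} to $R/\deg Y$ and integrate by parts. The form $\ddc\Psi'$ is a difference of positive closed forms of mass $d^{n-l}$. So the right side is at most $C\|\Psi'\|_Y+Csd^{n-l}$. By (\ref{ipp}) and (\ref{fibre}),
$$\|\Psi'\|_Y\leq\int_Y\Psi'\wedge\omega_{n-l}^a+Cd^{n-l}=\|\Psi\|_Y+Cd^{n-l}.$$
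Thus $G_l$ contributes at most $C\|\Psi\|_Y+Cd^n/\Lambda$.
\end{proof}

\section{Speed of convergence}

The first proof uses only Sections 2 and 3. Note that (\ref{ipp}) gives
\begin{equation}\label{green}
|\langle(\omega_n^p-T^p)\wedge[X],\Phi\rangle|\leq Cd^{-n}\|\Phi\|_{{\cal C}^2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th1}]
Apply Proposition \ref{loj} with some $1<\lambda'<\lambda$. Put $S:=[H]/\deg H$ and $a:=\dim X-p+1$, and let $\Psi_\eps$ be given by Proposition \ref{resol}. Take $n$ large. Put $r:=e^{-An}$, where $A$ is a large constant, and $\eps:=\exp(-C'n\lambda'^n)$ with $C'$ much larger than $A$. We have
$$L^nS_{[\eps]}=\omega_n^p-d^{-n}\ddc L^n\Psi_\eps,\qquad\|L^n\Psi_\eps\|_X\leq\|L^n\Sigma\|_X\leq C|\log\eps|\leq C\lambda^n.$$
By (\ref{green}), the required estimate holds for $S_{[\eps]}$.

For $\eps'<\eps$, consider the positive current $V:=d^{-n}L^n(\Psi_{\eps'}-\Psi_\eps)\wedge[X]$. It satisfies $\ddc V=L^n(S_{[\eps]}-S_{[\eps']})\wedge[X]$. By Propositions \ref{resol} and \ref{loj}, it is supported within distance $r$ of $Z_n$. We show that its mass is small.

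Write $\omega^a=\int[P]\,\d P$. Let $\eta$ be the measure of the set of subspaces $P$ passing within distance $Cr$ of $Z_n$, and let $R$ be their average, of mass 1. By (\ref{crofton}), $\eta\leq Ce^{Cn}r^2\leq d^{-2n}$ if $A$ is large. After regularization at scale $r$, the other subspaces still miss $\supp(V)$. So $\omega^a=(\omega^a)_{[r]}=\eta R_{[r]}$ near $\supp(V)$. Applying Proposition \ref{resol} to $R$ and integrating by parts, we get
$$\|V\|=\eta\int V\wedge R_{[r]}\leq\eta\|V\|+C\eta|\log r|.$$
Hence $\|V\|\leq Cd^{-n}$, uniformly in $\eps'$, and the estimate holds for $S_{[\eps']}$. It remains to let $\eps'\to0$: the proper intersections $f^{n*}\tau_\xi^*[H]\wedge[X]$ depend continuously on $\xi$ near 0.
\end{proof}

We turn to Theorem \ref{th2}. Its hypotheses are preserved by pull-back. So we may replace $f$ by an iterate and assume that $f^{-1}(Y)=Y$ for all $Y\in\Y$. From now on, only the constants written $C_S$, and the meaning of ``$N$ large'', depend on $H$ or $K$. In both cases (i) and (ii) we have:
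\begin{enumerate}
\item[(a)] $\int h_\E\,S\wedge\omega^{k-p}\leq C_S$;
\item[(b)] $\dist(\supp(S),Y)\geq1/C_S$ if $Y\in\Y$ and $\dim Y<p$;
\item[(c)] $\int|\log\dist(\supp(S),Y\cap P)|\,\d P\leq C_S$ if $Y\in\Y$ and $p\leq\dim Y<k$, where $P$ has codimension $\dim Y-p+1$.
\end{enumerate}
This is clear in case (ii). In case (i), no component of $H$ lies in $\E$, which gives (a), and (b) is part of the hypothesis. For (c), use $\dist(H,Y\cap P)\geq C_S^{-1}\dist(H\cap Y,P)^{C_S}$ and (\ref{crofton}).

Write $S_N:=L^NS$, $j:=\lfloor N/10\rfloor$ and $n:=N-j$. We first discard the scales much finer than $\exp(-d^n)$.

\begin{lemma}\label{stable}
There is $C_2\geq1$ such that, for $N$ large, $M\geq1$ and $\eps:=\exp(-C_2Md^n)$, the form $S':=L^n\big((S_j)_{[\eps]}\big)$ satisfies
$$|\langle S_N-S',\Phi\rangle|\leq C(M^{-1}+e^{-cN})\|\Phi\|_{{\cal C}^1}.$$
\end{lemma}
\begin{proof}
We use the notation of Section 5 with $Y=\P^k$. Put $s_0:=Md^n$ and $\psi:=\vartheta(\J_n/s_0)$. Here $\vartheta$ is smooth and concave, with $\vartheta(0)=0$, $0\leq\vartheta'\leq2$ and $\vartheta=1$ on $[1,\infty)$. Then $\ddc\psi$ is bounded above by a positive closed form of mass at most $4/M$. By (\ref{ipp}),
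$$\int\psi\,S_N\wedge\omega^{k-p}\leq\frac CM+\int_y\langle\mu_y^N,\psi\rangle\,(S\wedge\omega^{k-p})(y).$$
By (a), the points with $h_\E(y)>d^j$ contribute at most $C_Sd^{-j}$. For the others, apply Lemma \ref{markov} with $I=j$ at each time $t\leq n$, together with (\ref{back}). Outside a set of $\mu^N_y$-measure $Ne^{-cj}$, we get $\J_n\leq CNd^j(d^j+N)\leq d^n$, and so $\psi\leq2/M$. Thus $\|\psi S_N\|\leq C(M^{-1}+e^{-cN})$.

By (II) and the bound $|\nabla h_D|\leq e^{Ch_D}$, the form $f^n_*((1-\psi)\Phi)$ has ${\cal C}^1$ norm at most $e^{Cs_0}\|\Phi\|_{{\cal C}^1}$. For $C_2$ large, it follows that
$$|\langle S_N-S',(1-\psi)\Phi\rangle|\leq C\eps e^{Cs_0}\|\Phi\|_{{\cal C}^1}\leq e^{-s_0}\|\Phi\|_{{\cal C}^1}.$$
The currents $S_N$ and $S'$ have the same mass. So the choice $\Phi=\omega^{k-p}$ gives $\|\psi S'\|\leq\|\psi S_N\|+Ce^{-s_0}$. The lemma follows from these three estimates.
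\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We prove the following by induction on $m\geq p$. If $Y\in\Y$ has dimension $m$, there is $c_Y>0$, independent of $S$, such that $S_N$ is $e^{-c_YN}$-balanced along $Y$ for large $N$. For $Y=\P^k$, this and (\ref{green}) give the theorem.

Let $a$, $E$, $c$ and $C_1$ be as in Proposition \ref{away}. Put $I:=\lfloor\theta N\rfloor$ and $M:=e^{cI/2}$, where $0<\theta<1/(4C_1)$ will be chosen at the end. Let $\eps=e^{-s}$, $s:=C_2Md^n$, and $S'$ be as in Lemma \ref{stable}. Let $\Psi:=\Psi_\eps$ be the form given by Proposition \ref{resol} for $S_j$. Then
$$S'=\omega_n^p-\ddc(d^{-n}L^n\Psi).$$
By Lemma \ref{stable}, it is enough to show that $d^{-n}\|L^n\Psi\|_Y$ is exponentially small.

We first check that $\|\Psi\|_Y\leq C_SN$. For $Y=\P^k$ this is in Proposition \ref{resol}. Otherwise, (\ref{ipp}) gives $\|\Psi\|_Y\leq C+\int_Y\Psi\wedge\omega_j^a$. The current $[Y]\wedge\omega_j^a$ is the average of positive closed currents $R_P$ of mass $\deg Y$, supported in $f^{-j}(Y\cap P)$. The integral $\int K^1_t(S_j)\wedge R_P$ is bounded by $C$, and it vanishes if $2t<e^{-Cj}\dist(\supp(S),Y\cap P)$. So the bound follows from (c) and Proposition \ref{resol}.

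We have $\Psi\preceq\Sigma$ with $\|\Sigma\|\leq CMd^n$. By Proposition \ref{away}, the set $\{h_E\circ f^n\leq d^{n-C_1I}\}$ contributes to $d^{-n}\|L^n\Psi\|_Y$ at most
\begin{equation}\label{first}
C_SNd^{-n}+Ce^{-cI/2}.
\end{equation}

Put $s':=d^{n-C_1I}/C$ and $R:=d^{-(p-1)n}f^n_*([Y]\wedge\omega^a)$, a current of mass $\deg Y$. The rest of $Y$ contributes at most
$$d^{-n}\sum_{Y'}\int_{\{\dist(\cdot,Y')\leq e^{-s'}\}}\Psi\wedge R,$$
where $Y'$ runs over the components of $E$. Insert the upper bound for $\Psi$ from Proposition \ref{resol}. The term $\omega^{p-1}$ and the scales $t\geq e^{-s'}$ give at most $Cd^{-n}s'$.

Consider the scales $e^{-s}\leq t\leq e^{-s'}$, and note that $s'$ grows exponentially with $N$. If $\dim Y'<p$, then $\dist(\supp(S_j),Y')\geq e^{-Cj}/C_S$ by (b). So $K^1_t(S_j)$ vanishes on the domain of integration. If $\dim Y'\geq p$, the induction hypothesis says that $S_j$ is $e^{-c_{Y'}j}$-balanced along $Y'$, and Proposition \ref{near} applies. In total, the rest of $Y$ contributes at most
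\begin{equation}\label{second}
Cd^{-C_1I}+CM\big(Md^{C_1I}\big)^{2k}e^{-c'N},
\end{equation}
where $c'>0$ does not depend on $\theta$ or $S$. For $\theta$ small enough, both (\ref{first}) and (\ref{second}) decay exponentially in $N$, at a rate independent of $S$. This completes the induction.
\end{proof}

\end{document}
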